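\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}

\begin{document}

\title{On the water waves limit for the two-fluid Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}
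\maketitle

\begin{abstract}
We consider two viscous incompressible fluids, water and air, in the limit where the density of the air and both viscosities vanish. We prove that the global weak solutions converge in the energy space to the solution of the free boundary Euler equations, for as long as the latter is smooth. The convergence comes with a rate, and no relation between the small parameters is required.

Without surface tension we assume a Rayleigh-Taylor condition on the limit. With surface tension no sign condition is needed. These results are unconditional if the water stays away from the walls or slips on them with a vanishing friction. For gravity waves over a no-slip bottom we obtain a criterion of Kato type. We also derive the Saint-Venant equations with a moving shoreline.

The proofs rest on a relative energy inequality, tested with the Euler solution completed by a ``fake'' flow of the air.
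\end{abstract}

\section{Introduction}

This paper is concerned with the derivation of the water waves equations from the Navier-Stokes system for two fluids. The water waves equations, that is, the free boundary Euler equations, rest on two idealizations: the viscosity is dropped, and the air is replaced by a constant pressure. Both limits are singular. Viscous layers form on the two sides of the interface. If only the viscosity is dropped one is left with a vortex sheet, and without surface tension this problem is ill-posed in Sobolev spaces however light the air is \cite{Ebin}.

\medskip

The two limits have been justified separately, through uniform estimates on strong solutions. In the absence of air the inviscid limit is due to Masmoudi and Rousset \cite{MR}, see also \cite{EL,WX} for surface tension. For two inviscid fluids the limit of vanishing density ratio was obtained by Cheng, Coutand and Shkoller \cite{CCS} at fixed surface tension. Pusateri \cite{Pusateri} and Lannes \cite{Lannes13} allow the surface tension to vanish as well, provided that it remains large enough, compared with the density of the air, to prevent the Kelvin-Helmholtz instability.

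On the other hand the viscous two-fluid system has global weak solutions \cite{Lions,Abels}, in which the interface may roll up or break into droplets. Fischer and Hensel \cite{FH} proved weak-strong uniqueness in this class in the presence of surface tension. Their argument uses the viscous dissipation and degenerates in the inviscid limit. To the best of our knowledge it has remained open whether the solutions of the viscous two-fluid system converge to water waves.

\medskip

Our main results answer this question for gravity waves (Theorem \ref{ThGrav}) and for capillary waves (Theorem \ref{ThCap}). The convergence holds in the energy space, which is weaker than the topologies of the works above. In exchange it holds for all weak solutions, on any interval where the limit is smooth, and whatever the relative sizes of the small parameters. The same estimates give weak-strong uniqueness for the free boundary Euler equations. When the water adheres to a wall one meets the classical problem of the no-slip inviscid limit. We do not solve it, but for gravity waves we show that it is the only obstruction (Theorem \ref{ThKato}).

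We also treat the shallow water regime. The Saint-Venant equations have been derived from the water waves equations when the depth is bounded from below \cite{AL,Iguchi}. When there is a shoreline, they are well-posed in one horizontal dimension \cite{LM}, and a priori estimates are known for water waves \cite{Poyferre}, but we know of no derivation. Theorem \ref{ThShore} provides one, starting from the Navier-Stokes system.

\medskip

The method comes from the paper \cite{Sueur} by Sueur, which extends Kato's theorem \cite{Kato} to compressible fluids; see \cite{BNR,LTT} for recent developments. There the relative energy inequality of \cite{FJN} is applied to a weak solution and to the Euler solution. Since the latter is not an admissible test function, it is completed by a corrector which does not describe the true flow and only has to be cheap in energy. Here the Euler solution is not even defined in the air. We complete it by a fake air flow, which ignores the shear layer and solves no momentum equation. Its cost is of the order of the density of the air.

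It then remains to control the position of the interface without any help from the viscosity. We extend the Euler pressure across the free surface and use it as a potential for the water. This cancels the term which is linear in the velocity error. For gravity waves the resulting functional is coercive, and it is akin to the distance used in \cite{IPTT} to compare two strong solutions. For capillary waves we add the interface energy of \cite{FH}. The sum need not be coercive, and we repair this by an interpolation inequality (Lemma \ref{LemInterp}) with a weak norm that the transport equation controls by itself.

\subsection{The two-fluid Navier-Stokes system}

Let $N\in\{2,3\}$ and let $\Omega$ be a smooth bounded connected open subset of $\R^N$ or of $\T^{N-1}\times\R$, with outward normal $n_\Omega$. The unknowns are the indicator function $\chi$ of the water and the velocity $u$. We set
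\[
\rho:=\chi+\kappa(1-\chi),\qquad \mu:=\mu_w\chi+\mu_a(1-\chi),\qquad \nu:=\max(\mu_w,\mu_a),
\]
where $\kappa\in[0,1)$ is the density of the air and $\mu_w,\mu_a\geq0$ are the viscosities. The gravity potential is $G:=gx_N$ with $g\geq0$, and $\sigma\geq0$ is the surface tension. The system reads
\begin{gather}
\partial_t\chi+\div(\chi u)=0,\qquad \div u=0, \label{NS1}\\
\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla p+\rho\nabla G=\div(2\mu\,\D u)-\sigma\div(n\otimes n\,|\nabla\chi|). \label{NS2}
\end{gather}
Here $\nabla u$ is the Jacobian matrix, $\D u$ is its symmetric part, and $n:=-\nabla\chi/|\nabla\chi|$ is the outward normal to the water. On $\partial\Omega$ we prescribe
\begin{equation}\label{BC}
u\cdot n_\Omega=0,\qquad (2\mu\,\D u\,n_\Omega+\beta u)_{tan}=0,
\end{equation}
with a friction $\beta\in[0,\infty]$. The value $\beta=\infty$ stands for the no-slip condition, and in this case all the boundary integrals below are omitted. If $\nu=0$ we take $\beta=0$. If $\sigma=0$ the terms involving $|\nabla\chi|$ are omitted.

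Let $H$ be the space of the divergence free fields of $L^2(\Omega)$ which are tangent to $\partial\Omega$. We write $[f]_0^t:=f(t)-f(0)$, where $f(0)$ is computed from the initial data. For a smooth field $\varphi$ with values in $H$ we set
\begin{align*}
\cM_t(\varphi):={}&\Big[\int_\Omega\rho u\cdot\varphi\Big]_0^t
-\int_0^t\!\!\int_\Omega\Big(\rho u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-\rho\nabla G\cdot\varphi-2\mu\,\D u:\D\varphi\Big)\\
&+\beta\int_0^t\!\!\int_{\partial\Omega}u\cdot\varphi-\sigma\int_0^t\!\!\int_\Omega n\otimes n:\nabla\varphi\,d|\nabla\chi| .
\end{align*}
Such a field is called \emph{admissible} if $\beta<\infty$, or if $\beta=\infty$ and $\varphi$ vanishes on $\partial\Omega$. The energy is
\[
E(t):=\int_\Omega\Big(\frac12\rho|u|^2+\rho G\Big)+\sigma|\nabla\chi|(\Omega).
\]

\begin{Definition}\label{DefWeak}
Let $\chi_0$ be an indicator function and $u_0\in H$, with $E(0)<\infty$. We say that $(\chi,u)$ is a finite energy solution of \eqref{NS1}-\eqref{BC} on $[0,T]$ if there is a nonnegative function $e\in L^\infty(0,T)$ such that:
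\begin{itemize}
\item $\chi\in C([0,T];L^1(\Omega))$ takes its values in $\{0,1\}$ and $u\in L^2(0,T;H)$; if $\nu>0$ then $u\in L^2(0,T;H^1(\Omega))$, with zero trace if $\beta=\infty$;
\item for every $t$ and every $\phi\in C^1([0,T]\times\overline\Omega)$,
\begin{equation}\label{mass}
\Big[\int_\Omega\chi\phi\Big]_0^t=\int_0^t\!\!\int_\Omega\chi(\partial_t\phi+u\cdot\nabla\phi);
\end{equation}
\item for every admissible $\varphi$ and almost every $t$,
\begin{equation}\label{mom}
|\cM_t(\varphi)|\leq 3\int_0^t e\,\|\nabla\varphi\|_{L^\infty(\Omega)};
\end{equation}
\item for almost every $t$,
\begin{equation}\label{energy}
E(t)+e(t)+\int_0^t\!\!\int_\Omega2\mu|\D u|^2+\beta\int_0^t\!\!\int_{\partial\Omega}|u|^2\leq E(0).
\end{equation}
\end{itemize}
\end{Definition}

The usual weak solutions correspond to $e=0$. As for measure-valued solutions \cite{BDS}, the defect $e$ accounts for the energy hidden in oscillations. For a varifold solution \cite{Abels,FH} it is $\sigma$ times the excess of the mass of the varifold over the perimeter. We agree that $e(0)=0$.

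\begin{Theorem}\label{ThExist}
Let $\kappa,\mu_w,\mu_a>0$, $\sigma\geq0$, $\beta\in[0,\infty]$ and $T>0$. For all initial data as in Definition \ref{DefWeak} there is a finite energy solution on $[0,T]$.
\end{Theorem}

This is essentially known. For $\sigma=0$ and $\beta=\infty$, Lions \cite[Chapter 2]{Lions} constructs solutions with $e=0$. Surface tension is treated in \cite{Abels} for equal densities. Since we need unequal densities, we give a proof in Section \ref{SecExist}.

\subsection{Gravity waves}

The limit system, with a surface tension $\sigma^E\geq0$, describes an open set $D(t)\subset\Omega$ filled with water and its free surface $\Sigma(t):=\partial D(t)\cap\Omega$:
\begin{equation}\label{Euler}
\left\{\begin{array}{ll}
\partial_tu^E+u^E\cdot\nabla u^E+\nabla p^E+\nabla G=0,\quad \div u^E=0 &\text{in }D(t),\\
\Sigma(t)\text{ moves with the velocity }u^E,\quad p^E=\sigma^E\div_\Sigma n^E &\text{on }\Sigma(t),\\
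u^E\cdot n_\Omega=0&\text{on }\cW:=\partial\Omega\cap\partial D(t).
\end{array}\right.
\end{equation}
Here $n^E$ is the outward normal to $D(t)$. By a \emph{smooth solution} on $[0,T]$ we mean one for which $\Sigma(t)$ is a smooth family of nonempty compact hypersurfaces of $\Omega$, the air region $A(t):=\Omega\setminus\overline{D(t)}$ is connected, and $(u^E,p^E)$ is smooth up to the boundary. Thus there is no contact line, and the wet wall $\cW$ is a fixed union of components of $\partial\Omega$. Drops, overhanging waves and vorticity are allowed. For the local existence of such solutions we refer to \cite{Wu,Lannes05,Lindblad,CS}.

We set $\chi^E:=1_{D(t)}$ and $d:=\dist(\cdot,\Sigma(t))$. We fix a smooth divergence free extension $U$ of $u^E$ to $[0,T]\times\overline\Omega$ which vanishes on $\partial\Omega\setminus\cW$, see Proposition \ref{PropFake}. The error is measured by
\[
\E:=\cK+\cV,\qquad \cK:=\frac12\int_\Omega\rho|u-U|^2,\qquad \cV:=\int_\Omega|\chi-\chi^E|\,d .
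\]
Since the set $\{d<r\}$ has measure $O(r)$, we have
\begin{equation}\label{L1}
\|\chi-\chi^E\|_{L^1}^2\leq C\cV,\qquad \|\chi u-\chi^Eu^E\|_{L^2}^2\leq C(\E+\E^{1/2}).
\end{equation}
Finally we set $\beta_*:=\beta$ if $\cW\neq\emptyset$, and $\beta_*:=0$ if $\cW=\emptyset$.

When $\sigma^E=0$ we assume that, for some $c_0>0$,
\begin{equation}\label{RT}
p^E\geq c_0\,d\quad\text{in }D(t),\qquad t\in[0,T].
\end{equation}
This is the Rayleigh-Taylor condition on $\Sigma(t)$, together with the positivity of the pressure in the water. It holds for every irrotational wave over a flat bottom when $g>0$. Indeed $-\Delta p^E=|\nabla u^E|^2$ and $n_\Omega\cdot\nabla p^E=g$ on the bottom, so that the maximum principle and Hopf's lemma apply.

We can now state the first main result.

\begin{Theorem}\label{ThGrav}
Consider a smooth solution of \eqref{Euler} on $[0,T]$ with $\sigma^E=0$ which satisfies \eqref{RT}. There is a constant $C$, independent of $\kappa,\mu_w,\mu_a,\sigma,\beta$, such that if $\beta_*<\infty$ then every finite energy solution satisfies, for almost every $t\in(0,T)$,
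\[
\E(t)+\sigma|\nabla\chi(t)|(\Omega)\leq C\big(\E(0)+\sigma|\nabla\chi_0|(\Omega)+\kappa+\nu+\beta_*\big).
\]
\end{Theorem}

Let us stress that the initial velocity of the air is almost arbitrary, since it contributes at most $\kappa\int(1-\chi_0)|u_0|^2+C\kappa$ to $\E(0)$. When all the parameters vanish and $\E(0)=0$, we get $\chi=\chi^E$ and $\chi u=\chi^Eu^E$, which is weak-strong uniqueness for \eqref{Euler}.

The next result covers a wet wall with the no-slip condition. Let $\Gamma_r:=\{x\in\Omega:\dist(x,\cW)<r\}$.

\begin{Theorem}\label{ThKato}
Consider a solution of \eqref{Euler} as in Theorem \ref{ThGrav} and let $c>0$. Consider a sequence of finite energy solutions with $\sigma=0$, $\beta=\infty$, $e=0$ and $\nu>0$, along which $\kappa$, $\nu$ and $\E(0)$ tend to $0$. If
\begin{equation}\label{KatoCond}
\nu\int_0^T\!\!\int_{\Gamma_{c\nu}}|\nabla u|^2\to0,
\end{equation}
then $\esssup_{(0,T)}\E\to0$. The converse holds if $\min(\mu_w,\mu_a)/\nu$ is bounded from below by a positive constant.
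\end{Theorem}

Thus no condition is needed near the interface or near the dry walls.

\subsection{Capillary waves}

We now fix $\sigma=\sigma^E>0$. Let $s$ be the signed distance to $\Sigma(t)$, positive in the air. Choose $\ell_0>0$ such that, for all $t$, the set $\{d\leq2\ell_0\}$ is a smooth tubular neighbourhood of $\Sigma(t)$ contained in $\Omega$. Let $\eta\in C_c^\infty((-\ell_0,\ell_0);[0,1])$ be such that $\eta(r)=1-r^2$ near $0$ and $\eta(r)<1$ for $r\neq0$. Following \cite{FH} we set $\xi:=\eta(s)\nabla s$ and
\begin{equation}\label{defS}
\cS:=\int_\Omega(1-n\cdot\xi)\,d|\nabla\chi|=|\nabla\chi|(\Omega)-\int_\Omega\chi\div\xi\geq0 .
\end{equation}
Observe that $\cS\to0$ if $\chi\to\chi^E$ in $L^1$ and the perimeters converge. The second main result is the following.

\begin{Theorem}\label{ThCap}
Consider a smooth solution of \eqref{Euler} on $[0,T]$ with $\sigma^E=\sigma>0$. There is a constant $C$, independent of $\kappa,\mu_w,\mu_a,\beta$, such that if $\beta_*<\infty$ then every finite energy solution satisfies, for almost every $t\in(0,T)$,
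\[
\E(t)+\cS(t)\leq C\big(\E(0)+\cS(0)+\kappa+\nu+\beta_*\big).
\]
\end{Theorem}

Condition \eqref{RT} is not assumed here. The case $\kappa=\nu=0$ is again a weak-strong uniqueness theorem.

\subsection{Shallow water with a shoreline}

We write $x=(y,x_N)$ and $u=(u',u_N)$. Given a smooth function $b$ on $\T^{N-1}$ and a small aspect ratio $\delta>0$, we take
\[
\Omega=\{(y,x_N)\in\T^{N-1}\times\R:\ \delta b(y)<x_N<1\},\qquad g=1/\delta .
\]
Let $h$ and $V$ be smooth on $[0,T]\times\T^{N-1}$. We assume that $\nabla h\neq0$ on the shoreline $\{h=0\}$ and that the Saint-Venant equations
\begin{equation}\label{SV}
\partial_th+\div(hV)=0,\qquad \partial_tV+V\cdot\nabla V+\nabla(h+b)=0
\end{equation}
hold in the wet region $\{h>0\}$. The depth is $h_+:=\max(h,0)$, and the values of $h$ and $V$ in the dry region are only a smooth extension. Explicit solutions of this kind are given in \cite{Thacker}.

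Let $\zeta:=x_N-\delta b(y)$, and let $\psi$ be a smooth function with $\psi(\zeta)=\zeta$ for $\zeta\leq1/4$ and $\psi(\zeta)=0$ for $\zeta\geq1/2$. In this setting we define
\begin{equation}\label{UPshore}
U:=\big(\psi'(\zeta)V,\ -\psi(\zeta)\div V+\delta\psi'(\zeta)V\cdot\nabla b\big),\qquad P:=h-\frac\zeta\delta,\qquad \chi^S:=1_{\{P>0\}},
\end{equation}
and
\[
\E_\delta:=\frac1\delta\Big(\int_\Omega\Big(\frac12\rho|u-U|^2+|\chi-\chi^S|\,|P|\Big)+\sigma|\nabla\chi|(\Omega)\Big).
\]

\begin{Theorem}\label{ThShore}
There are $\delta_0>0$ and $C$, depending only on $b,h,V,\psi,T$, such that if $\kappa\leq\delta\leq\delta_0$ and $\beta<\infty$ then every finite energy solution satisfies, for almost every $t\in(0,T)$,
\[
\E_\delta(t)\leq C\Big(\E_\delta(0)+\delta^2+\frac{\kappa+\nu+\beta}{\delta}\Big).
\]
Moreover the depth and the discharge satisfy
\[
\Big\|\frac1\delta\int\chi\,dx_N-h_+\Big\|_{L^1}+\Big\|\frac1\delta\int\chi u'\,dx_N-h_+V\Big\|_{L^1}\leq C\big(\E_\delta^{1/2}+\E_\delta\big).
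\]
\end{Theorem}

For instance, if $\chi_0=\chi^S(0)$ and $u_0=U(0)$, convergence holds as soon as $\kappa+\nu+\beta+\sigma=o(\delta)$. Relative energies were used for a hydrostatic limit between rigid walls in \cite{Brenier}.

\section{Proof of Theorems \ref{ThGrav} and \ref{ThKato}}

We first prove a relative energy inequality for a general pair $(U,P)$. We then construct the fake air flow, and finally we estimate the remainder.

\subsection{Relative energy inequality}

Let $U$ and $P$ be smooth on $[0,T]\times\overline\Omega$, with $U(t)\in H$ and $|U|+|\partial_tU|+|\nabla U|\leq\Lambda$. We do not assume that $U$ is admissible. We set
\begin{gather*}
w:=u-U,\qquad L:=\partial_t+U\cdot\nabla,\qquad R:=LU+\nabla P+\nabla G,\qquad \cK:=\frac12\int_\Omega\rho|w|^2,\\
\cR:=\cK+\int_\Omega\chi|R-\kappa\nabla G|^2+\kappa+\nu+\beta\int_{\partial\Omega}|U|^2 .
\end{gather*}
In this subsection $C$ depends only on $\Lambda$ and on an upper bound for $|\Omega|$.

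\begin{Proposition}\label{PropRel}
Every finite energy solution satisfies, for almost every $t$,
\begin{multline}\label{rel}
\Big[\cK+\sigma|\nabla\chi|(\Omega)-\int_\Omega\chi P\Big]_0^t+e(t)\\
\leq-\cM_t(U)+\int_0^t\Big(C\cR-\int_\Omega\chi LP-\sigma\int_\Omega n\otimes n:\nabla U\,d|\nabla\chi|\Big).
\end{multline}
\end{Proposition}

\begin{proof}
Since $u(t)\in H$, the identity \eqref{mass} also holds with $\rho$ in place of $\chi$. We use it with $\phi=\frac12|U|^2-G$ and add \eqref{energy}. We then subtract $[\int\rho u\cdot U]_0^t$, expressed through the definition of $\cM_t(U)$. This gives
\[
\big[\cK+\sigma|\nabla\chi|(\Omega)\big]_0^t+e(t)\leq-\cM_t(U)+\int_0^t\Big(\cR_1+\cR_2+\cR_3-\sigma\int_\Omega n\otimes n:\nabla U\,d|\nabla\chi|\Big),
\]
where
\begin{gather*}
\cR_1:=-\int_\Omega\rho\,w\otimes w:\nabla U,\qquad
\cR_2:=\int_\Omega2\mu\,\D u:(\D U-\D u)+\beta\int_{\partial\Omega}u\cdot(U-u),\\
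\cR_3:=-\int_\Omega\rho\,(LU+\nabla G)\cdot w .
\end{gather*}
We have $\cR_1\leq2\Lambda\cK$, and Young's inequality gives $\cR_2\leq C\nu+\frac\beta4\int_{\partial\Omega}|U|^2$. Since $\int_\Omega\nabla G\cdot w=0$,
\[
\cR_3=\int_\Omega\chi w\cdot\nabla P-\int_\Omega\chi(R-\kappa\nabla G)\cdot w-\kappa\int_\Omega(1-\chi)LU\cdot w
\leq\int_\Omega\chi w\cdot\nabla P+C\cR .
\]
The first term on the right is linear in $w$ and is not small. It is removed by subtracting \eqref{mass} with $\phi=P$, which reads
$[\int\chi P]_0^t=\int_0^t\!\int\chi(LP+w\cdot\nabla P)$.
\end{proof}

\begin{Lemma}\label{LemSign}
Assume in addition that $|LP|\leq\Lambda|P|$, and set
\[
\cF:=\int_\Omega\big|\chi-1_{\{P>0\}}\big|\,|P|,\qquad \cX:=\cK+\cF+\sigma|\nabla\chi|(\Omega)+e .
\]
Then, for almost every $t$,
\begin{equation}\label{relsign}
\cX(t)\leq\cX(0)-\cM_t(U)+C\int_0^t(\cX+\cR).
\end{equation}
If $U$ is admissible, the term $\cM_t(U)$ can be omitted.
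\end{Lemma}

\begin{proof}
We have $\cF=\int(P_+-\chi P)$. Since $U(t)\in H$, we also have $\frac{d}{dt}\int P_+=\int1_{\{P>0\}}LP$. We add this identity to \eqref{rel} and use
\[
\int_\Omega(1_{\{P>0\}}-\chi)LP\leq\Lambda\cF,\qquad
\Big|\int_\Omega n\otimes n:\nabla U\,d|\nabla\chi|\Big|\leq\Lambda|\nabla\chi|(\Omega).
\]
The last assertion follows from \eqref{mom}.
\end{proof}

\subsection{A ``fake'' air flow}

From now on the constants may depend on the solution of the limit system and on its extension.

\begin{Proposition}\label{PropFake}
A smooth solution $(u^E,p^E)$ of \eqref{Euler} has a smooth extension $(U,P)$ to $[0,T]\times\overline\Omega$ such that $\div U=0$ and $U=0$ on $\partial\Omega\setminus\cW$. Any such extension satisfies
\begin{equation}\label{residual}
|R|\leq C(1-\chi^E)\,d .
\end{equation}
If $\sigma^E=0$ and \eqref{RT} holds, then $P$ can be chosen such that
\begin{equation}\label{signP}
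1_{\{P>0\}}=\chi^E,\qquad C^{-1}d\leq|P|\leq Cd,\qquad |LP|\leq C|P| .
\end{equation}
\end{Proposition}

\begin{proof}
Let $\tilde U$ be a smooth extension of $u^E$ which vanishes near $\partial\Omega\setminus\cW$. Its flow $\Phi_t$ maps $A(0)$ onto $A(t)$. The function $q:=\div\tilde U$ vanishes in $D(t)$, and it vanishes to infinite order on $\partial A(t)$. Its integral is zero because $\tilde U$ is tangent to $\partial\Omega$. With $J:=\det\nabla\Phi_t$, the function $J\,q\circ\Phi_t$ therefore has zero mean on $A(0)$ and belongs to $H^k_0(A(0))$ for every $k$.

The set $A(0)$ is smooth and connected. Its Bogovski\u{\i} operator is a linear right inverse of the divergence, which maps the functions of $H^k_0$ with zero mean continuously into $H^{k+1}_0$, for every $k$ \cite[Section III.3]{Galdi}. It provides $Z_0$, smooth in $(t,x)$ and vanishing to infinite order on $\partial A(0)$, such that $\div Z_0=J\,q\circ\Phi_t$. The field $Z:=(J^{-1}\nabla\Phi_t\,Z_0)\circ\Phi_t^{-1}$, extended by zero, is smooth and satisfies $\div Z=q$. We take $U:=\tilde U-Z$. For any smooth extension $P$ of $p^E$, the field $R$ is smooth and vanishes in $D(t)$, which gives \eqref{residual}.

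Assume now $\sigma^E=0$ and \eqref{RT}. Any smooth extension $\tilde P$ of $p^E$ satisfies $\tilde P\leq-c_0d/2$ in $A(t)\cap\{d<\ell\}$ for some $\ell>0$. Let $\theta$ be a smooth cut-off function, equal to $1$ near $\overline{D(t)}$ and vanishing in $A(t)\cap\{d\geq\ell/2\}$. Then $P:=\theta\tilde P-(1-\theta)$ has the first two properties in \eqref{signP}. Since $P$ vanishes on $\Sigma(t)$, which is transported by $U$, the function $LP$ vanishes on $\Sigma(t)$. Hence $|LP|\leq Cd\leq C|P|$.
\end{proof}

By \eqref{residual}, and since $U$ vanishes on the dry walls, we have
\begin{equation}\label{boundR}
\cR\leq C(\cK+\cV+\kappa+\nu+\beta_*)\quad\text{if }\beta_*<\infty,\qquad
\cR\leq C(\cK+\cV+\kappa+\nu)\quad\text{if }\beta=\infty .
\end{equation}

\subsection{Core of the proof of Theorem \ref{ThGrav}}

We apply Lemma \ref{LemSign} to the pair $(U,P)$ of Proposition \ref{PropFake}. Since $\beta_*<\infty$, either $\beta$ is finite or $U$ vanishes on the whole of $\partial\Omega$. In both cases $U$ is admissible. By \eqref{signP} the quantities $\cF$ and $\cV$ are comparable. Thus \eqref{relsign} and \eqref{boundR} give
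\[
\cX(t)\leq\cX(0)+C(\kappa+\nu+\beta_*)+C\int_0^t\cX .
\]
The function $\cX$ is bounded thanks to \eqref{energy}, and the Gronwall lemma concludes the proof.

\subsection{Core of the proof of Theorem \ref{ThKato}}

In view of \eqref{relsign} and \eqref{boundR}, the first assertion follows from the Gronwall lemma once we show that $\cM_t(U)\to0$ in $L^\infty(0,T)$. We use Kato's layer \cite{Kato}. Let $\ell:=c\nu$, $d_\cW:=\dist(\cdot,\cW)$ and $m:=\nabla d_\cW$. Let $\theta$ be a smooth function supported in $[0,1)$ with $\theta(0)=0$ and $\theta'(0)=1$. We define
\[
(v_F)_i:=\sum_j\partial_j\Big(\ell\,\theta(d_\cW/\ell)\,(U_im_j-m_iU_j)\Big).
\]
This field is divergence free, is supported in $\overline{\Gamma_\ell}$ and is equal to $U$ on $\cW$. It satisfies $|v_F|+|\partial_tv_F|+\ell|\nabla v_F|\leq C$. Since $U-v_F$ is admissible and $e=0$, we have $\cM_t(U)=\cM_t(v_F)$.

Let $I$ be the left hand side of \eqref{KatoCond}. By \eqref{energy}, $\sqrt\rho\,u$ is bounded in $L^\infty(0,T;L^2)$. Poincar\'e's inequality along the normals gives $\int_{\Gamma_\ell}|u|^2\leq C\ell^2\int_{\Gamma_\ell}|\nabla u|^2$. Therefore
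\[
|\cM_t(v_F)|\leq C\ell^{1/2}+\frac C\ell\int_0^T\!\!\int_{\Gamma_\ell}|u|^2+\frac{C\nu}{\ell^{1/2}}\|\nabla u\|_{L^2((0,T)\times\Gamma_\ell)}
\leq C\big(\nu^{1/2}+I+I^{1/2}\big),
\]
which tends to $0$.

Conversely, assume that $\esssup\E\to0$. By \eqref{L1}, $E(0)$ and $E(t)$ converge, uniformly for almost every $t$, to $\int_{D(t)}(\frac12|u^E|^2+G)$, and this quantity does not depend on $t$. Then \eqref{energy} shows that $\int_0^T\!\int_\Omega\mu|\D u|^2\to0$. Since $\|\nabla u\|_{L^2}^2=2\|\D u\|_{L^2}^2$ and $\nu\leq C\mu$, we obtain \eqref{KatoCond}.

\section{Proof of Theorem \ref{ThCap}}

We use again the pair $(U,P)$ of Proposition \ref{PropFake}, with no sign condition on $P$. The field $U$ is admissible.

\subsection{Relative energy inequality}

The choice of $\eta$ ensures that
\begin{equation}\label{coerc}
1-n\cdot\xi=\frac12|n-\xi|^2+\frac12(1-|\xi|^2),\qquad 1-|\xi|^2\geq C^{-1}d^2 .
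\end{equation}
On $\Sigma(t)$ we have $\div\xi=\div_\Sigma n^E$. By \eqref{Euler} the function $\Theta:=P-\sigma\div\xi$ thus vanishes on $\Sigma(t)$, and so does $L\Theta$. Hence $|\Theta|+|L\Theta|\leq C_0d$ for some constant $C_0$.

\begin{Lemma}\label{LemCap}
Let $\cX:=\cK+\cS+\cV+e$. For almost every $t$,
\[
(\cK+\sigma\cS+e)(t)\leq C_0\cV(t)+C\big(\cX(0)+\kappa+\nu+\beta_*\big)+C\int_0^t\cX .
\]
\end{Lemma}

\begin{proof}
By \eqref{defS}, $\sigma|\nabla\chi|(\Omega)-\int\chi P=\sigma\cS-\int\chi\Theta$. Let $M:=\nabla U$. Since $\div U=0$ we have $L\div\xi=\div(L\xi-M\xi)$, and therefore
\[
\int_\Omega\chi LP=\int_\Omega\chi L\Theta+\sigma\int_\Omega n\cdot(L\xi-M\xi)\,d|\nabla\chi| .
\]
We insert these identities in \eqref{rel}, add $[\int\chi^E\Theta]_0^t=\int_0^t\!\int\chi^EL\Theta$, and use \eqref{mom}. With $a:=n-\xi$ we get
\begin{multline*}
\Big[\cK+\sigma\cS+\int_\Omega(\chi^E-\chi)\Theta\Big]_0^t+e(t)\\
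\leq\int_0^t\Big(C(\cR+e)+\int_\Omega(\chi^E-\chi)L\Theta-\sigma\int_\Omega n\cdot(Ma+L\xi)\,d|\nabla\chi|\Big).
\end{multline*}
The integrals involving $\Theta$ and $L\Theta$ are bounded by $C_0\cV$, and $\cR$ is bounded by \eqref{boundR}. For the last integral we write, as in \cite{FH},
\[
n\cdot(Ma+L\xi)=a\cdot Ma+a\cdot(M^T\xi+L\xi)+\xi\cdot L\xi .
\]
The function $Ls$ vanishes on $\Sigma(t)$. It follows that $\xi\cdot L\xi=\eta(s)\eta'(s)Ls=O(d^2)$. It also follows that on $\Sigma(t)$ the vector $M^T\xi+L\xi=\nabla(Ls)$ is normal, so that $M^T\xi+L\xi=\lambda\xi+O(d)$ in $\Omega$ with $\lambda$ bounded. Finally $a\cdot\xi=(1-|\xi|^2)-(1-n\cdot\xi)$. By \eqref{coerc} we conclude that $|n\cdot(Ma+L\xi)|\leq C(1-n\cdot\xi)$, so that the last integral is bounded by $C\cS$.
\end{proof}

\subsection{An interpolation inequality}

The term $C_0\cV(t)$ in Lemma \ref{LemCap} is not under a time integral. In order to absorb it we introduce the weak norm
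\[
\cN:=\sup\Big\{\int_\Omega(\chi-\chi^E)\phi\ :\ \|\phi\|_{C^1(\overline\Omega)}\leq1\Big\}.
\]

\begin{Lemma}\label{LemInterp}
For every $\theta>0$ there is $C_\theta$ such that, for all $t\in[0,T]$ and all $\chi\in BV(\Omega;\{0,1\})$,
\[
\cV\leq\theta\cS+C_\theta\cN^2 .
\]
\end{Lemma}

If the interface is the graph of a function $f$ over $\Sigma(t)$ with small slope, then $\cV$ is comparable to $\|f\|_{L^2}^2$ and $\cS$ controls $\|\nabla f\|_{L^2}^2$, so that this is a classical inequality. The point is that $\chi$ is arbitrary. We use a height function similar to those of \cite{FH}, and standard properties of $BV$ functions for which we refer to \cite[Chapter 3]{AFP}.

\begin{proof}
Let $\ell\in(0,\ell_0/2)$ be small. The constants $C$ below are independent of $\ell$, the constants $C_\ell$ may depend on it, and all of them are uniform in $t$. We write $\Sigma=\Sigma(t)$ and set
\[
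v:=\int_{\{d>\ell\}}|\chi-\chi^E| .
\]

\emph{Step 1. Slicing.} Let $X(y,s):=y+s\,n^E(y)$ for $y\in\Sigma$ and $|s|<\ell_0$, let $J$ be its Jacobian, and let $\tilde\chi:=\chi\circ X$. For a Borel set $B\subset\Sigma$ we set
\[
\hat B:=X\big(B\times(-\ell,\ell)\big),\qquad m(B):=\int_{\hat B}(1-n\cdot\xi)\,d|\nabla\chi| ,
\]
so that $m(\Sigma)\leq\cS$. Identifying measures through $X$, we have
\begin{equation}\label{slices}
\partial_s\tilde\chi=-J^{-1}(n\cdot\nabla s)\,|\nabla\chi|,\qquad |\nabla_y\tilde\chi|\leq C|n-\xi|\,|\nabla\chi| ,
\end{equation}
the second inequality because $\xi$ is parallel to $\nabla s$.

For almost every $y$ the function $\tilde\chi(y,\cdot)$ has finitely many jumps in $(-\ell,\ell)$. Let $k(y)$ be the number of its upward jumps. Where $n\cdot\nabla s<0$ we have $1-n\cdot\xi\geq1$. Hence \eqref{slices} and the slicing theorem give
\begin{equation}\label{up}
\int_Bk\,dy\leq Cm(B).
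\end{equation}
There are at most $k(y)+1$ downward jumps. Therefore $\int_{\hat B}n\cdot\xi\,d|\nabla\chi|\leq C\int_B(k+1)\,dy$, and
\begin{equation}\label{per}
|\nabla\chi|(\hat B)\leq C\big(m(B)+|B|\big).
\end{equation}
We define the height function
\[
f(y):=\int_{-\ell}^{\ell}\big(\tilde\chi(y,s)-1_{\{s<0\}}\big)\,ds\in[-\ell,\ell].
\]
If $k(y)=0$ then $\tilde\chi(y,s)=1_{\{s<f(y)\}}$ on $(-\ell,\ell)$, and $\int_{-\ell}^\ell|\tilde\chi-1_{\{s<0\}}|\,|s|\,ds=f(y)^2/2$. On the other fibres this integral is at most $\ell^2$. By \eqref{up} we obtain
\begin{equation}\label{step1}
\cV\leq C\|f\|_{L^2(\Sigma)}^2+C\ell^2\cS+Cv .
\end{equation}

\emph{Step 2. Estimate of the height.} By \eqref{slices}, \eqref{coerc}, \eqref{per} and the Cauchy-Schwarz inequality, $f$ belongs to $BV(\Sigma)$ and, for every open set $B\subset\Sigma$,
\begin{equation}\label{gradf}
|\nabla f|(B)^2\leq Cm(B)\big(m(B)+|B|\big).
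\end{equation}
We cover $\Sigma$ by geodesic balls $B_i$ of radius $\ell$, with an overlap bounded independently of $\ell$. We choose $\omega_i\in C_c^\infty(B_i)$ with $0\leq\omega_i\leq C/|B_i|$ and $\int\omega_i=1$, and we set $f_i:=\int f\omega_i$. We claim that
\begin{equation}\label{local}
\|f-f_i\|_{L^2(B_i)}^2\leq C\ell^2m(B_i).
\end{equation}
If $m(B_i)>|B_i|$ this follows from $|f|\leq\ell$. Otherwise we use the Poincar\'e-Sobolev inequality in dimension $N-1\leq2$, which reads $\|f-f_i\|_{L^2(B_i)}^2\leq C\ell^{3-N}|\nabla f|(B_i)^2$. Together with \eqref{gradf} and $|B_i|\leq C\ell^{N-1}$ it gives \eqref{local}.

To estimate $f_i$ we use in the definition of $\cN$ the function $\omega_i(y)\vartheta(s/\ell)/J$, where $\vartheta\in C_c^\infty((-2,2))$ is equal to $1$ on $[-1,1]$. This gives $|f_i|\leq C_\ell(\cN+v)$. We sum \eqref{local} over $i$ and use \eqref{step1} and $v^2\leq Cv$ to get
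\begin{equation}\label{step2}
\cV\leq C\ell^2\cS+C_\ell(\cN^2+v).
\end{equation}
We now fix $\ell$ such that $C\ell^2\leq\theta/2$.

\emph{Step 3. The region far from the surface.} The set $\Omega\cap\{d>\ell\}$ is smooth and has finitely many components, on each of which $\chi^E$ is constant. By \eqref{coerc} its measure for $|\nabla\chi|$ is at most $C_\ell\cS$. If $v$ is less than half of the volume of each component, the relative isoperimetric inequality gives $v^{1-1/N}\leq C_\ell\cS$, that is, $v\leq C_\ell v^{1/N}\cS$. Hence there is $v_0>0$ such that, for $v\leq v_0$, the last term $C_\ell v$ in \eqref{step2} is at most $\theta\cS/2$. This proves the lemma when $v\leq v_0$.

Assume finally that $v>v_0$. We always have $\cV\leq C_1$ for some constant $C_1$, so we may assume that $\cS\leq C_1/\theta$. Then $\chi$ is bounded in $BV$ by \eqref{defS}. The pairs $(t,\chi)$ satisfying this bound and $\|\chi-\chi^E(t)\|_{L^1}\geq v_0$ form a compact subset of $[0,T]\times L^1$, on which $\cN$ is continuous and positive. Thus $\cN\geq c>0$ there, and $\cV\leq C_1c^{-2}\cN^2$.
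\end{proof}

\subsection{Core of the proof of Theorem \ref{ThCap}}

Let $t\in[0,T]$ and let $\phi$ be the solution of $L\phi=0$ whose value at time $t$ is a given function with $C^1$ norm at most $1$. Then $\phi$ is bounded in $C^1$ and $\int\chi^E\phi$ is constant in time. Therefore \eqref{mass} gives
\[
\Big[\int_\Omega(\chi-\chi^E)\phi\Big]_0^t=\int_0^t\!\!\int_\Omega\chi w\cdot\nabla\phi .
\]
Only the velocity of the water appears on the right hand side. Using \eqref{L1} at the initial time we deduce that
\[
\cN(t)^2\leq C\cV(0)+C\int_0^t\cK .
\]
We apply Lemma \ref{LemInterp} with $\theta=\sigma/(2C_0+2)$ and get, for almost every $t$,
\[
(C_0+1)\cV(t)\leq\frac\sigma2\cS(t)+C\cV(0)+C\int_0^t\cK .
\]
Adding this to the inequality of Lemma \ref{LemCap} yields
\[
\cX(t)\leq C\big(\cX(0)+\kappa+\nu+\beta_*\big)+C\int_0^t\cX ,
\]
and the Gronwall lemma concludes the proof.

\section{Proof of Theorem \ref{ThShore}}

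We apply Lemma \ref{LemSign} to the pair \eqref{UPshore}. All the constants in this section are independent of $\delta$. A direct computation shows that $\div U=0$ and $L\zeta=-\psi(\zeta)\div V$. Thus $U$ is tangent to the bottom $\{\zeta=0\}$. For $\delta_0$ small it vanishes near the lid. Hence $U$ is admissible, and it is bounded in $C^1$.

Let $r_1$ and $r_2$ be the left hand sides of the two equations in \eqref{SV}. They are smooth and vanish on $\{h\geq0\}$. Since $\nabla h\neq0$ on $\{h=0\}$, and since $P\leq h$, we have
\[
|r_1|+|r_2|\leq Ch_-\leq CP_- ,
\]
where $h_-$ and $P_-$ denote the negative parts.

In the region $\zeta\leq1/4$ we find
\[
LP=r_1-P\div V,\qquad R=(r_2,LU_N),\qquad |LU_N|\leq C(\zeta+\delta).
\]
Moreover $\zeta=\delta(h-P)\leq C\delta+\delta P_-$, and $h_-$ and $\delta P_-$ are bounded. In the region $\zeta\geq1/4$ we have $P_-\geq1/(8\delta)$ for $\delta_0$ small, whereas $|LP|\leq C/\delta$ and $|R|\leq C$. In both regions we thus obtain
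\[
|LP|\leq C|P|,\qquad |R|^2\leq C(\delta^2+P_-).
\]
Next, the set $\{|P|<r\}$ has measure at most $C\delta r$. Hence $\int|\chi-\chi^S|\leq C\delta r+\cF/r$ for all $r>0$, which gives
\begin{equation}\label{volume}
\int_\Omega|\chi-\chi^S|\leq C(\delta\cF)^{1/2},\qquad \int_\Omega\chi\leq C\delta+\cF .
\end{equation}
Since $\int\chi P_-\leq\cF$, $|\nabla G|=1/\delta$ and $\kappa\leq\delta$, it follows that
\[
\int_\Omega\chi|R-\kappa\nabla G|^2\leq C\cF+C\Big(\delta^2+\frac{\kappa^2}{\delta^2}\Big)(\delta+\cF)\leq C(\cF+\delta^3+\kappa).
\]
Lemma \ref{LemSign} and the Gronwall lemma now give $\cX(t)\leq C(\cX(0)+\delta^3+\kappa+\nu+\beta)$. Since $\cX=\delta\E_\delta+e$, this is the first estimate of Theorem \ref{ThShore}.

For the second one we observe that $\int\chi^S\,dx_N=\delta h_+$ and $\int\chi^SU'\,dx_N=\delta h_+V$. We then write $\chi u'-\chi^SU'=\chi(u'-U')+(\chi-\chi^S)U'$ and use the Cauchy-Schwarz inequality and \eqref{volume}.

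\section{Proof of Theorem \ref{ThExist}}\label{SecExist}

Let $X_1\subset X_2\subset\cdots$ be finite dimensional spaces of admissible fields independent of time, whose union is dense among such fields for the $C^1$ norm. We look for $u_m\in C^1([0,T];X_m)$, with flow $\Phi_m$, such that $u_m$ and $\chi_m:=\chi_0\circ\Phi_m^{-1}$ satisfy $\cM_t(\varphi)=0$ for all $\varphi\in C^1([0,T];X_m)$. The initial value of $u_m$ is the orthogonal projection of $u_0$ on $X_m$.

We pull back all the integrals by $\Phi_m$. The measure $\nabla\chi_m$ is the image of $\operatorname{cof}(\nabla\Phi_m)\nabla\chi_0$, and the mass matrix is invertible since $\kappa>0$. We thus obtain an ordinary differential equation for $(\Phi_m,u_m)$ in $C^1(\overline\Omega)\times X_m$, with a locally Lipschitz right hand side. Since
\[
\frac d{dt}|\nabla\chi_m|(\Omega)=-\int_\Omega n_m\otimes n_m:\nabla u_m\,d|\nabla\chi_m| ,
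\]
the choice $\varphi=u_m$ gives \eqref{energy} with equality and with $e=0$. The solution is therefore global.

By Korn's inequality, a subsequence of $u_m$ converges weakly in $L^2(0,T;H^1)$ to some $u$. Along a further subsequence $\chi_m$ converges in $C([0,T];L^1)$ to some $\chi$. This follows from \eqref{mass} and the $BV$ bound if $\sigma>0$, and from the stability theory for transport equations \cite{DL,Lions} if $\sigma=0$. In particular \eqref{mass} holds in the limit. Let $E+e$ be a weak-$*$ limit in $L^\infty(0,T)$ of the approximate energies. By lower semicontinuity, $e\geq0$ and \eqref{energy} holds.

Let $\varphi\in C^1([0,T];X_k)$ for some $k$. The functions $t\mapsto\int\rho_mu_m\cdot\varphi$ are equicontinuous, and all the terms of $\cM_t(\varphi)$ pass to the limit except the convective term and the capillary term. For these we observe that, if $Q$ is a matrix with $|Q|\leq\alpha$, the functions
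\[
z\mapsto\frac32\alpha|z|^2\pm Q:z\otimes z,\qquad z\mapsto3\alpha|z|\pm\frac{Q:z\otimes z}{|z|}
\]
are nonnegative and convex. For the second one, note that if $z$ and $\tau$ are orthonormal, the second derivative of $Q:z\otimes z/|z|$ in the direction $\tau$ is $2Q:\tau\otimes\tau-Q:z\otimes z$. We take $Q=\nabla\varphi(t,x)$ and $\alpha=\|\nabla\varphi(t)\|_{L^\infty}$, and we apply the first function to $\sqrt{\rho_m}\,u_m$ and the second one to $\sigma\nabla\chi_m$. Weak lower semicontinuity, with each of the two signs, gives \eqref{mom}. By density \eqref{mom} holds for every admissible $\varphi$, which completes the proof.

\end{document}
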